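\documentclass[12pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage[alphabetic, initials]{amsrefs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{A three circles theorem for planar graphs\\ and for the Sierpi\'nski carpet}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a random walk on a planar graph which satisfies Harnack's inequality also satisfies a three circles theorem, with an exponentially small error. No periodicity or reversibility is assumed, and on graphs of bounded density the error is optimal for every such walk. The same argument gives a three circles theorem on the Sierpi\'nski carpet. Hence harmonic functions on the carpet have the unique continuation property, and its Laplacian has no localized eigenfunctions. The proof combines Fomin's determinant with a count of nodal domains.
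\end{abstract}

\section{Introduction}
Let $u$ be a harmonic function on $\Zb^2$, and let $Q_u(n)$ be the mean of $|u|^2$ after $n$ steps of the simple random walk. Lippner and Mangoubi proved the following form of Hadamard's theorem.

\begin{theorem}[\cite{lm15}, \cite{lm17}]
\label{thm:lm}
$Q_u(2n)\leq 2\sqrt{Q_u(n)Q_u(4n)}+2^{-\sqrt n}Q_u(4n)$. The error cannot be lowered to $2^{-n^{1/2+\eps}}$, even if the factor $2$ is replaced by a larger constant.
\end{theorem}

They asked in \cite{lm17} how the optimal error depends on the underlying random walk and its geometry. For most walks it is not even known that there is a three circles theorem. We study this for the inequality
\begin{equation}
\label{ineq:3ct}
M(2R)\leq C M(R)^{\alpha}M(4R)^{1-\alpha}+Ce^{-cR}M(4R)\ ,
\end{equation}
where $M(r)$ is the maximum of $|u|$ in the disc $B(z,r)$. The exponent $\alpha>0$ is not required to be $1/2$. The error $2^{-\sqrt n}$ above is tied to the exact exponent, and it becomes exponential once the radii are perturbed \cite{lm15}.

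Inequalities of this type are known on $\Zb^d$ \cite{gm}, \cite{blms}, on periodic graphs \cite{bcg}, \cite{bfj}, for discrete Schr\"odinger operators \cite{frrs} and for periodic elliptic equations \cite{aks}. Their proofs use polynomial approximation or Carleman estimates, and both rest on translation invariance of the principal part. We show that in the plane Harnack's inequality is enough.

\begin{definition}
\label{def:walk}
Let $G$ be a connected graph drawn in $\Rb^2$ with noncrossing polygonal edges. Assume that each bounded set meets finitely many edges and that all faces have diameter at most~$1$. Let $p(x,y)$ be transition probabilities, positive exactly when $x$ and $y$ are neighbors. A function is \emph{harmonic} at $x$ if $u(x)=\sum_y p(x,y)u(y)$. We call $(G,p)$ a \emph{planar Harnack walk} with constant $\Lambda$ if, for all $z\in\Rb^2$ and $r\geq1$, every $h\geq0$ which is harmonic in $B(z,\Lambda r)$ satisfies $h(x)\leq\Lambda h(y)$ for all vertices $x,y\in B(z,r)$.
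\end{definition}

After rescaling, this covers arbitrary uniformly elliptic conductances on $\Zb^2$ or on a periodic planar graph \cite{delmotte}. It also covers all uniformly elliptic balanced walks on $\Zb^2$ \cite{kt}, which are in general not reversible.

\begin{theorem}
\label{thm:graph}
For every $\Lambda$ there exist $C,c>0$ and $\alpha\in(0,1)$ such that \eqref{ineq:3ct} holds for every planar Harnack walk with constant $\Lambda$, every $z\in\Rb^2$ and $R\geq1$, and every $u$ harmonic in $B(z,4R)$.
\end{theorem}

No walk of bounded density does better, so the exponential order of the error is universal in this class.

\begin{theorem}
\label{thm:sharp}
Consider a planar Harnack walk with a bounded number of vertices in each unit disc. For all $A>0$ and $\alpha\in(0,1)$ there is $C$ such that for each $R\geq C$ there are $z$ and a function $u$ harmonic in $B(z,4R)$ with
$$M(2R)>AM(R)^{\alpha}M(4R)^{1-\alpha}+e^{-CR}M(4R)\ .$$
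\end{theorem}

For uniformly elliptic equations in the plane with measurable coefficients, the three circles theorem is obtained from quasiconformal maps (see \cite{ae}). This route is not available on graphs, where a nonzero harmonic function may vanish on a large disc. In dimension three Harnack's inequality does not imply unique continuation at all \cite{miller}.

Our proof uses no Euclidean analysis, and it also applies to the standard Sierpi\'nski carpet $K\subset[0,1]^2$. Consider a strong Markov process $\xi$ on $K$ with continuous paths, which leaves every disc of radius $1/2$ almost surely and satisfies
\begin{equation}
\label{ineq:hit}
\Pb_x\big(\xi \text{ leaves } B(x,\rho)\text{ before hitting } y\big)\leq\Lambda\,(|x-y|/\rho)^{\zeta}
\end{equation}
for some $\Lambda,\zeta>0$, all $x,y\in K$ and all $\rho\leq1/2$. The Brownian motion of Barlow and Bass \cite{bb89} is such a process (see Section~\ref{sec:uc}). Now let $M(r)=\sup_{K\cap B(x,r)}|u|$.

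\begin{theorem}
\label{thm:carpet}
There exist $L,C\geq 2$ and $\alpha\in(0,1)$, depending only on $\Lambda$ and $\zeta$, such that for all $x\in K$, $r\leq1/C$ and $u$ harmonic in $B(x,Lr)$
$$M(2r)\leq C M(r)^{\alpha}M(Lr)^{1-\alpha}\ .$$
\end{theorem}

\begin{corollary}
\label{cor:uc}
Let $\Delta$ be the generator of Brownian motion on $K$, let $U\subset K$ be open and connected, and let $V$ be a bounded real Borel function. A solution of $\Delta u=Vu$ in $U$ which vanishes on a nonempty open subset of $U$ vanishes identically. In particular, no eigenfunction of $\Delta$ vanishes on a nonempty open subset of $K$.
\end{corollary}

The Sierpi\'nski gasket, and many other finitely ramified fractals, do have localized eigenfunctions \cite{bk}. As far as we know, Corollary~\ref{cor:uc} is new even for $V=0$.

\subsection{Ideas and outline of proof}
Suppose that $|u|\leq M$ on a large disc $\Omega$, that $u$ is tiny on a small disc, and that $u>m$ at some point in between. A \emph{channel} is a set which the walk traverses with a prescribed probability.
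\begin{enumerate}
\item By the maximum principle, $u>m$ along a path $\Gamma$ which runs to $\partial\Omega$. We lay $N$ disjoint channels from the small disc to $\Gamma$. On a graph each is traversed with probability $e^{-CN}$.
\item Fomin's identity \cite{fomin} bounds an $N\times N$ determinant of hitting probabilities from below by the product of these probabilities. This gives a function $v$, harmonic away from $\Gamma$, with $|v|\leq m$, which alternates in sign $N/2$ times in the small disc with amplitude $me^{-CN}$.
\item The function $u+v$ alternates in the same way, and it is positive on $\Gamma$. Its negative nodal domains must therefore run to $\partial\Omega$, and by planarity they are distinct. They form $N/4$ disjoint channels of probability $(m/M)e^{-CN}$.
\item So many disjoint channels must be narrow. If $\Omega$ is $L$ times larger than the small disc, one of them has probability at most $L^{-cN}$. For large $L$ this forces $m\leq e^{-N}M$.
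\end{enumerate}
On a graph there is room for $N\approx R$ channels and no more, which explains the error in \eqref{ineq:3ct}. On the carpet the cost $N$ is replaced by a quantity $\kappa(N)$ which we do not compute. It suffices to show that the same quantity governs steps 1 and~4.

Planarity and the maximum principle were used to prove unique continuation on graphs by Bou-Rabee, Cooperman and Ganguly \cite{bcg}. Step~4 is a form of the classical argument of Carleman and Ahlfors. Lemma~\ref{lem:whitney} adapts an idea of Ancona \cite{ancona}, and the use of reflections in the carpet follows \cite{bb89} and \cite{bourdon-kleiner}.

\paragraph{A guide to the reader.}
The main idea is in Section~\ref{sec:dichotomy}, and Section~\ref{sec:graph} deduces Theorem~\ref{thm:graph} from it. Sections~\ref{sec:carpet} and~\ref{sec:arcs} treat the carpet and do not depend on Sections~\ref{sec:graph} and~\ref{sec:sharp}. The determinant inequality is proved in Section~\ref{sec:det}. On a first reading it may be regarded as Fomin's theorem.

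\section{Notation and definitions}
Discs $B(z,r)$ are open, and $B_r=B(0,r)$. A continuum is a compact connected set. The constants $C,c>0$ may depend on $\Lambda$ and $\zeta$. They depend on $L$ only when written $C_L,c_L$. We may assume throughout that $u$ is real.

\begin{definition}
A \emph{planar diffusion} in a disc $\Omega$ is a strong Markov process $\xi$ with continuous paths in a closed set $X\subset\Rb^2$, which leaves $\Omega$ almost surely, such that for each $\rho>0$
\begin{equation}
\label{eqn:points}
\Pb_x\big(\xi\text{ hits } y\text{ before leaving }B(x,\rho)\big)\to1\quad\text{as }|x-y|\to0\ ,
\end{equation}
uniformly in $x,y\in X\cap\overline\Omega$.
\end{definition}

The process in \eqref{ineq:hit} is an example. Another is the \emph{cable diffusion} of a walk on a plane graph. Here $X$ is the union of the edges, each parametrized by $[0,1]$. The process is a Brownian motion inside the edges, and at a vertex $x$ it enters the edge $xy$ with weight $p(x,y)$. The successive distinct vertices it visits form the given walk.

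For open $D\subset\Omega$ let $\tau_D$ be the first time at which $\xi\notin D$. A continuous function $w$ on $X\cap\overline D$ is \emph{harmonic in $D$} if $w(\xi_{t\wedge\tau_D})$ is a martingale. A discrete harmonic function, extended linearly along the edges, is harmonic for the cable diffusion. For continuous $f$ the function $\Eb_xf(\xi_{\tau_D})$ is continuous by \eqref{eqn:points}, and so it is harmonic. If $w$ is harmonic, $|w|\leq M$ and $w(x)>t\geq0$, optional stopping gives
\begin{equation}
\label{ineq:stopping}
\Pb_x\big(w(\xi_s)>t\text{ for all } s\leq\tau_D\big)\geq (w(x)-t)/M\ .
\end{equation}

\begin{definition}
A \emph{channel} from $x$ to $Y$ of \emph{strength} $\theta>0$ is a compact set $T\subset X$ such that, with probability at least $\theta$, the diffusion started at $x$ hits $Y$ without having left $T$.
\end{definition}

\begin{definition}
Distinct points $x_1,\dots,x_n\in X\cap D$ form a \emph{fan} in $D$ if they are joined to a point $o\in D\setminus X$ by arcs in $D$ which meet each other only at $o$ and meet $X$ only at their endpoints. We number them in the cyclic order of the arcs at $o$.
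\end{definition}

Points which are accessible from one component of $D\setminus X$ form a fan.

\begin{lemma}
\label{lem:topology}
Let $x_1,\dots,x_n$ be a fan in a Jordan domain $D$. Let $E_i\subset X\cap\overline D$ be continua which meet $\partial D$, with $x_i\in E_i$.
\begin{enumerate}
\item[(a)] If the $E_i$ are pairwise disjoint, then any points $y_i\in E_i\cap\partial D$ lie on $\partial D$ in the cyclic order of their indices.
\item[(b)] If $n$ is even and $E_i\cap E_j=\emptyset$ whenever $i-j$ is odd, then the $E_i$ are pairwise disjoint.
\end{enumerate}
\end{lemma}
\begin{proof}
We may take $D$ to be round and replace the continua by arcs in their small neighborhoods in $\overline D$. In (a), continue each arc from $y_i$ to infinity along a ray. We get $n$ arcs from $o$ to $\infty$ with disjoint interiors, and the claim follows from the Jordan curve theorem. In (b), suppose that $E_i$ meets $E_j$, $i\neq j$. We get a Jordan curve through $o$ which separates the arcs of the fan leading to $x_{i+1}$ and $x_{j+1}$. But these arcs are connected, away from the curve, through $E_{i+1}$, the exterior of $D$ and $E_{j+1}$.
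\end{proof}

\begin{lemma}
\label{lem:optimize}
Let $0\leq\eps\leq m\leq M$. Let $0<H_1\leq H_2\leq\dots$ be finite or unbounded, with $H_{i+1}\leq3H_i$. If $m\leq C(e^{AH_i}\eps+e^{-H_i}M)$ for all $i$, then
$$m\leq C'\eps^{\alpha}M^{1-\alpha}+2Ce^{-\sup H_i}M\ ,$$
where $\alpha=1/(3A+3)$ and $C'$ depends only on $C$ and $H_1$.
\end{lemma}
\begin{proof}
The case $\eps=0$ is clear. Put $H=\log(M/\eps)/(A+1)$. If $H<H_1$, use $m\leq M$. Otherwise take the last $H_i\leq H$, for which $m\leq2Ce^{-H_i}M$. Either it ends the sequence or $H_i>H/3$.
\end{proof}

\section{Channels out of a set where $u$ is small}
\label{sec:dichotomy}
We fix a planar diffusion in a disc $\Omega$ and an odd number $N$.

\subsection{Interpolation on a fan}
The next lemma is proved in Section~\ref{sec:det}.

\begin{lemma}
\label{lem:det}
Let $x_1,\dots,x_N$ be a fan in a Jordan domain $D\subset\Omega$. Let $T_i$ be pairwise disjoint channels from $x_i$ to $\partial D$ of strengths $\theta_i$. Then there are disjoint compact sets $J_1,\dots,J_N\subset X\cap\partial D$ such that
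$$\det\big(\Pb_{x_i}(\xi_{\tau_D}\in J_j)\big)\geq\theta_1\cdots\theta_N\ .$$
\end{lemma}

Applying Cramer's rule to the whole matrix would lose a factor $\theta^N$. We avoid this by passing to a minor of maximal weighted volume.

\begin{lemma}
\label{lem:interpolation}
In Lemma~\ref{lem:det} suppose that $\theta_1\cdots\theta_N>\theta^N$, where $0<\theta<1$. There are a set $I$ of at least $N/2$ indices and a linear map $s\mapsto v_s$ from $\Rb^I$ to the harmonic functions in $D$ such that
$$v_s(x_i)=s_i\quad(i\in I),\qquad \sup|v_s|\leq N\theta^{-2}\max|s_i|\ .$$
\end{lemma}
\begin{proof}
Approximate the indicators of the $J_j$ by continuous functions $f_j$ with disjoint supports and values in $[0,1]$. Let $h_j(x)=\Eb_xf_j(\xi_{\tau_D})$ and $A=(h_j(x_i))$. We can arrange that $\det A\geq\theta^N$. The matrix $A$ is substochastic, so its minors have absolute value at most~$1$.

Choose sets $I,J$ of equal size maximizing $|\det A_{IJ}|\,\theta^{-2|I|}$, the empty minor being $1$. The maximum is at least $\theta^{-N}$, hence $|I|\geq N/2$. By maximality and Cramer's rule, the entries of $A_{IJ}^{-1}$ are at most $\theta^{-2}$ in absolute value. Take $v_s=\sum_{j\in J}(A_{IJ}^{-1}s)_jh_j$, and note that $\sum_j h_j\leq1$.
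\end{proof}

\subsection{From channels to $\Gamma$ to channels to $\partial\Omega$}

\begin{proposition}
\label{prop:key}
Let $u$ be harmonic in $\Omega$ with $|u|\leq M$. Suppose that $u>m>0$ on a path $\Gamma\subset X\cap\overline\Omega$ which ends on $\partial\Omega$. Let $x_1,\dots,x_N$ be a fan in $\Omega$, and let $T_i\subset\Omega$ be pairwise disjoint channels from $x_i$ to $\Gamma$, the product of whose strengths exceeds $\theta^N$, $0<\theta<1$. Put $a=m\theta^2/N$, and assume that $|u(x_i)|\leq a/2$ for all $i$.

Then $\lfloor N/4\rfloor$ of the points $x_i$ are joined to $\partial\Omega$ by pairwise disjoint connected channels in $\overline\Omega$ of strength $a/(8M)$.
\end{proposition}
\begin{proof}
No $x_i$ lies on $\Gamma$, so $\Gamma$ misses the arcs of the fan. Cover $\Gamma$ by finitely many closed discs in general position, each meeting $\Gamma$. Take them so small that they miss these arcs and that $u>m$ on their intersection with $X\cap\overline\Omega$. Remove them from $\Omega$, and let $D$ be the component which contains the fan. The discs and the exterior of $\Omega$ form a connected set, so $D$ is a Jordan domain. Each $T_i$ is a channel from $x_i$ to $\partial D$, and $u>m$ on $X\cap\Omega\cap\partial D$.

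Take $I$ from Lemma~\ref{lem:interpolation}. Choose $2\lfloor N/4\rfloor$ indices in $I$ and give them signs $\sigma_i=\pm1$ which alternate cyclically. The lemma provides $v$, harmonic in $D$, with $|v|\leq m$ and $v(x_i)=\sigma_ia$ for these indices. The function $w=u+v$ is harmonic in $D$ and satisfies
$$|w|\leq2M,\qquad \sigma_iw(x_i)\geq a/2,\qquad w>0\ \text{ on } X\cap\Omega\cap\partial D\ .$$
Let $E_i$ be the component of $\{y\in X\cap\overline D:\sigma_iw(y)\geq a/4\}$ which contains $x_i$. By \eqref{ineq:stopping} it is a channel from $x_i$ to $\partial D$ of strength $a/(8M)$. By Lemma~\ref{lem:topology}(b) the $E_i$ are pairwise disjoint. If $\sigma_i=-1$, then $E_i$ can meet $\partial D$ only on $\partial\Omega$.
\end{proof}

\section{Planar graphs: Proof of Theorem~\ref{thm:graph}}
\label{sec:graph}
We fix a planar Harnack walk. Its edges have diameter at most $1$, and every point of the plane is within distance $1$ of a vertex. Let $L\geq20$, let $R$ be large and put $\Omega=B_{LR-2}$.

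\subsection{Steering the walk}

\begin{lemma}
\label{lem:steer}
Let $r\geq C$ and let $\gamma$ be a curve of length $\ell$. Start the walk within distance $r$ of the initial point of $\gamma$. With probability at least $e^{-C(1+\ell/r)}$ an initial part of the walk, drawn along the edges, is within uniform distance $6r$ of a parametrization of $\gamma$.
\end{lemma}
\begin{proof}
It is enough to show that from a vertex $x\in B(z,2r)\setminus B(z,r)$ the walk enters $B(z,r)$ before leaving $B(z,4r)$ with probability $q\geq c$. Take a vertex $y$ within distance $1$ of $z$. Let $h$ be the probability of hitting $y$ before leaving $B(z,4r)$. By Harnack's inequality along chains of discs, the values of $h$ on $B(z,2r)\setminus B(z,r/2)$ are comparable. They are positive because $G$ is connected. The walk enters $B(z,r)$ inside this annulus, so $h(x)\leq q\cdot Ch(x)$.
\end{proof}

By taking curves which cross themselves, we can force the walk to make circuits. In particular, for $s\geq C$, the walk from $y$ surrounds $B(y,s)$ before leaving $B(y,4s)$ with probability at least $c$.

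\begin{lemma}
\label{lem:narrow}
Let $C\leq n\leq R/C$. Let $E_1,\dots,E_n$ be disjoint continua in the drawn graph, each meeting $B_R$ and $\partial\Omega$. There is $k$ such that, from any vertex of $B_{2R}$, the probability of leaving $B_{LR/2}$ using only edges contained in $E_k$ is at most $L^{-cn}$.
\end{lemma}
\begin{proof}
Call $k$ \emph{narrow} at radius $\rho$ if each point of $E_k\cap\partial B_\rho$ is within $4\pi\rho/n$ of some other $E_j$. The indices which are not narrow give points of $\partial B_\rho$ at mutual distances greater than $4\pi\rho/n$. So there are at most $n/2$ of them. Consider the radii $\rho_i=3R(1+100/n)^i\leq LR/3$, of which there are at least $cn\log L$. Some $k$ is narrow at half of them.

Suppose that $k$ is narrow at $\rho_i$ and that the walk first leaves $B_{\rho_i}$ along an edge in $E_k$. It is then within $s=14\rho_i/n$ of another $E_j$. With probability at least $c$ it makes a circuit which meets $E_j$ before it leaves $B_{\rho_{i+1}}$. Now apply the strong Markov property.
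\end{proof}

\subsection{Creating a fan}
The faces of $G$ are too small to carry a large fan. We create a large face by conditioning the walk to avoid a path $S$. Let $\phi(x)$ be the probability of leaving $\Omega$ before hitting $S$. The \emph{conditioned walk} lives on the subgraph spanned by $\{\phi>0\}$, and in $\Omega$ its transition probabilities are $p(x,y)\phi(y)/\phi(x)$. If $S\subset B_{R/2}$, then Lemma~\ref{lem:steer} gives
\begin{equation}
\label{ineq:phi}
c_L\leq\phi\leq1\quad\text{outside } B_{2R/3}\ .
\end{equation}

\begin{lemma}
\label{lem:fan}
Let $C\leq N\leq R/C$. Let $\Gamma$ be a path along the edges from a vertex $x_0\in B_{2R}$ to $\partial\Omega$, with no vertex in $B_R$. There is a path $S\subset B_{R/2}$ with the following property. The cable diffusion of the conditioned walk has a fan of $N$ vertices in $B_R$, joined to the vertex set of $\Gamma$ by disjoint channels in $B_{5R}$ of strength $c_Le^{-C_1N}$. The constant $C_1$ does not depend on $L$.
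\end{lemma}
\begin{proof}
Cut the annulus $|x_0|+R/8<|y-x_0|<|x_0|+R/4$ into $N$ concentric annuli of equal width. Let $U_i$ be the set of vertices in the middle half of the $i$th one. By Lemma~\ref{lem:steer} there is a path $S\subset B_{R/2}$, following the segment from $0$ to $-\frac38Rx_0/|x_0|$, which crosses all these annuli.

Let $F(x)$ be the probability of hitting $\Gamma$ before leaving $U_i$. Let $f(x)$ be the probability of doing so without visiting $S$, and put $\mu=\max_SF$. The path $S$ has a vertex within distance $1$ of the middle circle of the annulus. From there the walk surrounds $x_0$ inside $U_i$ with probability at least $e^{-C_1N}$, and then it has met $\Gamma$. So $\mu\geq e^{-C_1N}$. Stopping the walk on $S$ gives
$$F\leq f+\mu(1-\phi)\ .$$
By the maximum principle there is a path from $S$ to $\Gamma$ along which $F\geq\mu$. Let $x_i$ be the vertex following its last visit to $S$. Then $\phi(x_i)>0$ and $f(x_i)\geq\mu\phi(x_i)$. By \eqref{ineq:phi}, the conditioned walk from $x_i$ hits $\Gamma$ before leaving $U_i$ with probability at least $c_L\mu$.

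As the $i$th channel take the edges of the subgraph which have an endpoint in $U_i$. The $x_i$ are neighbors of the deleted connected set $S$, so they form a fan.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{thm:graph}]
First let $u$ be harmonic in $B_{LR}$, and write $\eps=M(R)$, $m=M(2R)$, $M=M(LR)$. We claim that for odd $N$ with $C\leq N\leq R/C$
\begin{equation}
\label{ineq:linear}
m\leq C_Le^{3C_1N}\big(\eps+L^{-cN}M\big)\ .
\end{equation}
We may assume that $\eps<m/2$ and that $u(x_0)=m$ for some $x_0\in B_{2R}$. By the maximum principle there is a path $\Gamma$ from $x_0$ to $\partial\Omega$ along edges on which $u\geq m$. It has no vertex in $B_R$, so Lemma~\ref{lem:fan} applies.

Let $u_0$ be equal to $u$ on $S$, zero outside $\Omega$, and harmonic in $\Omega\setminus S$. Then $|u_0|\leq\eps$, and $u-u_0$ vanishes wherever $\phi$ does. Hence $\tilde u=(u-u_0)/\phi$ is harmonic for the conditioned walk. By \eqref{ineq:phi} and the maximum principle,
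$$|\tilde u|\leq C_L\eps\ \text{ at the vertices of } B_R,\qquad |\tilde u|\leq C_LM,\qquad \tilde u>m/2\ \text{ on }\Gamma\ .$$
Apply Proposition~\ref{prop:key} to $\tilde u$. Its parameter $a$ is at least $c_Lme^{-3C_1N}$. If the assumption on the values at the fan fails, then $C_L\eps>a/2$ and \eqref{ineq:linear} holds.

Otherwise we get $\lfloor N/4\rfloor$ disjoint connected channels from $B_R$ to $\partial\Omega$ of strength $c_La/M$. When the diffusion traverses a channel, its walk uses only edges contained in that channel. From a vertex outside $B_R$, probabilities for the conditioned walk are at most $C_L$ times the original ones, by \eqref{ineq:phi}. So Lemma~\ref{lem:narrow} gives $c_La/M\leq C_LL^{-cN}$, and \eqref{ineq:linear} follows again.

Fix $L$ so that $e^{3C_1}L^{-c}\leq e^{-1}$. Lemma~\ref{lem:optimize} then yields
$$M(2R)\leq CM(R)^{\alpha}M(LR)^{1-\alpha}+Ce^{-cR}M(LR)$$
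around any center. To pass to \eqref{ineq:3ct}, take $z=0$ and $M(4R)=1$. We may assume that $R$ is large. Put $\rho=R/L$ and $\mu(y)=\max_{B(y,\rho)}|u|+e^{-c\rho}$. For $y,y'\in B_{2R}$ with $|y-y'|\leq\rho$ we have just shown that $\mu(y')\leq C\mu(y)^{\alpha}$. Iterating $2L+1$ times from $y=0$ gives \eqref{ineq:3ct}, with new constants.
\end{proof}

\section{Sharpness of the error: Proof of Theorem~\ref{thm:sharp}}
\label{sec:sharp}
\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Write $r$ for the radius in the statement, and put $R=C_2r$ with $C_2$ large. Apply Lemma~\ref{lem:fan} with $L=20$, any admissible $\Gamma$, and an odd $N$ comparable to $R$. Then apply Lemma~\ref{lem:interpolation} with $D=B_R$. We get a space of dimension at least $N/2$ of functions $v$, harmonic in $B_R$ for the conditioned diffusion, such that $\max_i|v(x_i)|\geq e^{-CR}\sup|v|$.

Put $f=\phi v$ where $\phi>0$, and $f=0$ at the other vertices. This function is harmonic for the original walk in $B_{R-1}\setminus S$. Normalize $\sup|v|=1$, so that $|f|\leq1$. By the maximum principle for $v$ and by \eqref{ineq:phi}, $|f|\geq e^{-C_3r}$ at some vertex within distance $1$ of the circle $\partial B_{3R/4}$.

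Fix $z_0$ on this circle. The number of vertices $y$ with $r\leq|y-z_0|\leq r+1$ is $O(r)$, which is less than $N/2$ if $C_2$ is large. So we can choose $v$ such that $f$ vanishes at all of them, and hence on $B(z_0,r)$.

Suppose that the conclusion of the theorem fails for $f$, at radius $r$ and with constant $C$, at every center $z\in\partial B_{3R/4}$. Put $\mu(z)=\max_{B(z,r)}|f|+e^{-Cr}$. Then $\mu(z')\leq(A+2)\mu(z)^{\alpha}$ whenever $|z-z'|\leq r$. Starting from $z_0$, a bounded number $j$ of such steps covers the circle. Hence
$$e^{-C_3r}\leq(A+2)^{1/(1-\alpha)}e^{-C\alpha^jr}\ ,$$
which is false when $C$ is large.
\end{proof}

\section{The carpet: Proof of Theorem~\ref{thm:carpet}}
\label{sec:carpet}
A \emph{cell} of level $k$ is one of the $8^k$ closed squares of side $3^{-k}$ kept at the $k$th stage of the construction of $K$. A \emph{hole} is a removed open square. The boundary of each cell lies in $K$.

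\subsection{The cost of $n$ disjoint crossings}
\begin{definition}
An \emph{$n$-system} consists of $n$ disjoint polygonal arcs $\alpha_j\subset K$ which join the left and right sides of the unit square and meet its boundary only at their endpoints, away from the corners. Let $d_j(y)$ be the distance from $y$ to the other arcs and to the top and bottom sides. The \emph{cost} of the system is $\sum_j\int_{\alpha_j}ds/d_j$. We write $n\kappa(n)$ for the infimum of the cost.
\end{definition}

\begin{lemma}
\label{lem:kappa}
$\kappa$ is finite and nondecreasing, $\kappa(n)\geq n$, and $\kappa(2n)\leq3\kappa(n)$.
\end{lemma}
\begin{proof}
The horizontal segment at height $1/3$ is a $1$-system. Deleting the most expensive arc shows that $\kappa$ is nondecreasing. On each vertical line choose one point of each arc. At these points $\sum d_j\leq1$, so $\sum1/d_j\geq n^2$, and $\kappa(n)\geq n$ follows. Finally, place copies of an $n$-system in the three bottom cells of level $1$, reflecting the middle copy, and do the same in the three top cells. This is a $2n$-system of at most six times the cost.
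\end{proof}

The next two lemmas say that $\kappa$ describes arcs in any position and at any scale. They are proved in Section~\ref{sec:arcs}.

\begin{lemma}
\label{lem:corridor}
Let $x\in K$, $r\leq1/10$ and $N\geq2$. Let $\Gamma\subset K\setminus B(x,r)$ be a path from $B(x,2r)$ to $\partial B(x,3r)$. There are $N$ disjoint polygonal arcs $\beta_j\subset K\cap B(x,Cr)$ which lead to $\Gamma$ from the boundary of a single hole, lying in $B(x,r)$ with its boundary, such that
$$\sum_j\int_{\beta_j}\frac{ds}{d_j}\leq CN\kappa(N),\qquad d_j(y)=\min\Big(r,\dist\big(y,\textstyle\bigcup_{i\neq j}\beta_i\big)\Big)\ .$$
\end{lemma}

\begin{lemma}
\label{lem:uncross}
For each $A\geq1$ there is $C$ with the following property. Let $x\in K$, $\rho=3^{-k}$ and $n\geq C$. Let $\gamma_1,\dots,\gamma_n$ be disjoint paths in $K\cap\overline{B(x,10\rho)}$ from $\partial B(x,\rho)$ to $\partial B(x,10\rho)$. Suppose that they are cut into altogether $m$ pieces, each of diameter at most $A$ times its distance from the other paths. Then $m\geq n\kappa(n)/C$.
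\end{lemma}

\subsection{A strong channel contains a short path}
Let $\Omega=B(x,Lr)$ with $Lr$ small.

\begin{lemma}
\label{lem:whitney}
Let $T$ be a channel from $y\in B(x,r)$ to $\partial\Omega$ of strength $q$. Let $E\subset K$ be compact, disjoint from $T$ and meeting $B(x,r)$. Then $T$ contains a path from $y$ to $\partial B(x,(L-1)r)$ made of at most $C(1+\log(1/q))$ pieces, each of diameter at most $C$ times its distance from $E$.
\end{lemma}
\begin{proof}
By \eqref{ineq:hit} there is $A\geq1$ such that, from a point at distance $d$ from $E$, the diffusion moves a distance $Ad$ before hitting $E$ with probability at most $1/2$. Define $\beta\leq1$ and $A'$ by $(A+1)^\beta=5/4$ and $(A')^{\beta}=8$.

Let $t_0=0$. Put $d_j=\dist(\xi_{t_j},E)$ if $t_j<\tau_\Omega$, and $d_j=0$ otherwise. Let $t_{j+1}$ be the first time after $t_j$ at which $|\xi-\xi_{t_j}|=Ad_j$ or $\dist(\xi,E)=d_j/A'$. Then
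$$\Eb\,d_{j+1}^\beta\leq\Big(\frac12\cdot\frac54+\frac18\Big)\Eb\,d_j^\beta=\frac34\,\Eb\,d_j^\beta\ .$$
Since $d_0\leq2r$ and $(\sum d_j)^\beta\leq\sum d_j^\beta$, Markov's inequality gives
$$\Pb\Big(A\sum_{j\geq m}d_j\geq r\Big)\leq C(3/4)^m\ .$$
This is less than $q$ for some $m\leq C(1+\log(1/q))$. Hence some trajectory stays in $T$ until $\tau_\Omega$ and moves less than $r$ between $t_m$ and $\tau_\Omega$. Its first $m$ pieces contain the required path.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{thm:carpet}]
We may assume that $u$ is continuous on $K\cap\overline\Omega$, by working with a slightly smaller $L$. Put $\eps=M(r)$ and $M=M(Lr)$, and let $\eps<m<M(2r)$. Changing the sign of $u$ if needed, \eqref{ineq:stopping} gives a path $\Gamma$ from $B(x,2r)$ to $\partial\Omega$ on which $u>m$. It misses $B(x,r)$.

Let $N\geq C$ be odd, and take the arcs of Lemma~\ref{lem:corridor}. Their initial points form a fan. The sets
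$$T_j=K\cap\bigcup_{y\in\beta_j}\overline{B(y,d_j(y)/3)}$$
are compact and pairwise disjoint, and they lie in $\Omega$ if $L$ is large. By \eqref{ineq:hit}, the diffusion from $y\in\beta_j$ hits any given point of $K$ within distance $cd_j(y)$ before leaving $T_j$, with probability at least $1/2$. The arc $\beta_j$ is traversed in $C(1+\int_{\beta_j}ds/d_j)$ such steps. So Proposition~\ref{prop:key} applies with $\theta=e^{-C\kappa(N)}$, and $a\geq me^{-C_4\kappa(N)}$ because $\kappa(N)\geq N$.

Either $\eps>a/2$, or there are $n=\lfloor N/4\rfloor$ disjoint channels from $B(x,r)$ to $\partial\Omega$ of strength $q=a/(8M)$. In the second case apply Lemma~\ref{lem:whitney} to each channel, with $E$ the union of the others. There are at least $c\log L$ radii $\rho=27^{-i}$ with $r\leq\rho\leq(L-1)r/10$. For each of them keep the part of each path between its first visits to $\partial B(x,\rho)$ and to $\partial B(x,10\rho)$. These parts occupy disjoint time intervals. So for some $\rho$ they have altogether at most $Cn(1+\log(1/q)/\log L)$ pieces. By Lemmas~\ref{lem:uncross} and~\ref{lem:kappa},
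$$\kappa(N)\leq C\Big(1+\frac{\log(1/q)}{\log L}\Big)\ .$$
For $N$ large this means $q\leq L^{-c\kappa(N)}$. In both cases
$$m\leq8e^{C_4\kappa(N)}\big(\eps+L^{-c\kappa(N)}M\big)\ .$$
Fix $L$ so that $e^{C_4}L^{-c}\leq e^{-1}$. The numbers $\kappa(N)$ are unbounded and $\kappa(N+2)\leq3\kappa(N)$. The theorem follows from Lemma~\ref{lem:optimize} on letting $m\to M(2r)$.
\end{proof}

\subsection{Unique continuation}
\label{sec:uc}
We use the following standard facts about Brownian motion on $K$ (see \cite{bb92}, \cite{kigami}). Its Dirichlet form is a resistance form. For some $\gamma>0$ the resistance between $x$ and $y$ is comparable to $|x-y|^\gamma$, and the resistance between $x$ and $K\setminus B(x,\rho)$ is comparable to $\rho^\gamma$. The expected exit time from a disc tends to zero uniformly with the radius.

These facts imply \eqref{ineq:hit}. Indeed, if $|x-y|\leq\rho/2$, the probability of leaving $B(x,\rho)$ before hitting $y$, viewed as a function of the starting point, vanishes at $y$ and has energy at most $C\rho^{-\gamma}$. So its value at $x$ is at most $C(|x-y|/\rho)^{\gamma/2}$.

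A solution of $\Delta u=Vu$ is a continuous function for which $u(\xi_t)\exp(-\int_0^tV(\xi_s)\,ds)$ is a local martingale up to the exit from $U$. Eigenfunctions are the case of constant $V$.

\begin{proof}[Proof of Corollary~\ref{cor:uc}]
Let $y\in U$ be a limit of points near which $u$ vanishes. Take a small disc $B$ around $y$ with $K\cap\overline B\subset U$. By Khasminskii's lemma we may assume that $\Eb_x e^{2\|V\|_\infty\tau_B}\leq2$ for all $x$. Put
$$Z=\exp\Big(-\int_0^{\tau_B}V(\xi_s)\,ds\Big),\qquad \phi(x)=\Eb_xZ\ .$$
Then $2^{-1/2}\leq\phi\leq2^{1/2}$, and $\phi$ is continuous by \eqref{ineq:hit} and the bound on exit times. The measures $\phi(x)^{-1}Z\,d\Pb_x$ define a diffusion in $B$, the Doob transform, for which $u/\phi$ is harmonic. By the Cauchy--Schwarz inequality, an event of probability $q$ has new probability at most $2\sqrt q$. So \eqref{ineq:hit} holds, with exponent $\zeta/2$, for discs contained in $B$.

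The proof of Theorem~\ref{thm:carpet} involves only discs within a bounded multiple of $Lr$ from $x$. Hence there is $r_1>0$ such that, for $x$ near $y$ and $r\leq r_1$, if $u$ vanishes on $B(x,r)$ then it vanishes on $B(x,2r)$. Choose such an $x$ with $|x-y|<r_1$ near which $u$ vanishes. By iteration $u=0$ on $B(x,r_1)$, a neighborhood of $y$. Thus the interior of the zero set is closed in $U$.
\end{proof}

\section{Two estimates for arcs in the carpet}
\label{sec:arcs}
This section is purely geometric.

\subsection{Unfolding a system: Proof of Lemma~\ref{lem:corridor}}
Let $n=C_5N$ with $C_5$ large, and take an $n$-system of cost at most $2n\kappa(n)$. Replace each arc by its part up to the vertical midline together with the mirror image of that part. The system $(\alpha_j)$ is now symmetric, and its cost is at most $4n\kappa(n)\leq CN\kappa(N)$.

Choose $k$ with $r/90\leq3^{-k}<r/30$. A cell of level $k-1$ containing $x$ lies in $B(x,r)$. Let $F$ be its central hole. We may assume that $\Gamma\subset\overline{B(x,3r)}$.

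\emph{Finding $\Gamma$.} Divide the plane into triadic squares of side $3^{-k}$. Put a scaled copy of the system in each square lying in the bottom row of its parent. Put a transposed copy in each square lying in the left column of its parent. For each $j$ the copies of $\alpha_j$ form a grid, and every path of diameter greater than $6\cdot3^{-k}$ meets this grid. So $\Gamma$ meets it. The meeting point is in $K$, so it belongs to a copy drawn in a cell. Only boundedly many cells meet $\Gamma$. Hence, if $C_5$ is large, there is a copy in a single cell $Q$ of which $N$ arcs meet $\Gamma$. Say that it is horizontal. Then $Q$ has a horizontal neighbor among the cells.

\emph{The corridor.} Call two cells adjacent if they share a side. The eight children of a cell form a cycle, and adjacent cells have three adjacent pairs of children. The parent of $Q$ is joined to the cell containing $F$ by a chain of adjacent cells of bounded length. So there is a chain of bounded length of cells of level $k$, avoiding $Q$, from a cell adjacent to $F$ to a horizontal neighbor of $Q$. Take a shortest such chain $Q_1,\dots,Q_{l-1}$ and put $Q_l=Q$. The other horizontal neighbor of $Q$ is not in the chain. Each $Q_i$ has an entry side and an exit side. The entry of $Q_1$ is on $\partial F$, and the exit of $Q_l$ is opposite to its entry.

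\emph{Folding.} If the entry and exit of $Q_i$ are opposite, fold $Q_i$ along the midline parallel to them. Otherwise fold it along the diagonal through their common corner. Then apply a similarity of $Q_i$ onto $[0,1]^2$ which takes the entry to the left side. The resulting map $\pi_i$ satisfies $\pi_i^{-1}(K)=K\cap Q_i$. It takes the entry and the exit onto the left side, and the other two sides into the top and bottom. There are two choices of $\pi_i$, which differ by a vertical flip. Choose $\pi_l$ so that $\pi_l^{-1}(\alpha_j)$ is the given copy, and then choose $\pi_{l-1},\dots,\pi_1$ so that consecutive maps agree on the common side.

Each $\pi_i^{-1}(\alpha_j)$ contains an arc from the entry to the exit. So for $N$ values of $j$ the set $\bigcup_i\pi_i^{-1}(\alpha_j)$ contains an arc $\beta_j$ from $\partial F$ to $\Gamma$. Let $y\in\beta_j\cap Q_i$, and let $d$ be the distance from $\pi_i(y)$ to the other arcs of the system and to the top and bottom. A segment from $y$ shorter than $3^{-k}d$ passes between cells of the chain only through entries and exits. It may also end in $F$ or in the square beyond $Q$, neither of which is in the chain. So it meets no other $\beta_{j'}$. Therefore the arcs $\beta_j$ are disjoint, and their total cost is at most $2l$ times the cost of the system. \qed

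\subsection{Folding paths into a system: Proof of Lemma~\ref{lem:uncross}}
Rescale so that $\rho=1$. The paths then lie in $\hat K=K+\Zb^2$. Let $\mathcal G$ be the group of isometries of $\Zb^2$, which preserves $\hat K$. For $z\in\gamma_k$ let $d(z)$ be the distance from $z$ to the other paths. Define
$$\delta(y)=\min\Big(1,\ \min_{g\in\mathcal G}\ \min_{z\in\bigcup\gamma_k}\big(d(z)+|gy-z|\big)\Big)\ .$$
This function is positive, $1$-Lipschitz and $\mathcal G$-invariant, and $\delta\leq d$ on the paths. Call a cell $Q$ of side $s$ \emph{big} if $\min_Q\delta<100s$. The unit square is big, and so are all ancestors of a big cell.

\emph{There are at most $Cm$ big cells.} Let $s_i$ be the distance of the $i$th piece from the other paths. For consecutive pieces of a path these numbers differ by a factor of at most $A+1$. If $Q$ is big and $s\leq1/100$, then some image $gQ$ is within $100s$ of a piece with $s_i<100s$. The image determines $Q$ up to eight possibilities.

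Consider a maximal run of consecutive pieces with $s_i<100s$. It is either a whole path or is next to a piece with $s_i\geq100s$. In both cases $\sum s_i\geq cs$ over the run. Being connected, the run is then covered by $C\sum s_i/s$ discs of radius $s$. So the number of big cells of side $s$ is at most $C\sum_{s_i<100s}s_i/s$. Summing over $s=3^{-j}$ proves the claim.

A \emph{leaf} is a cell which is not big but has a big parent. There are at most $Cm$ leaves, and they cover $K$. On a leaf of side $s$ we have $100s\leq\delta\leq310s$. Hence each disc $B(y,\delta(y)/2)$ meets at most $C_6$ leaves.

\emph{Each path $\sigma$ in $[0,1]^2$ from the bottom to the top meets at least $n/28$ leaves.} Seven reflected copies of $\sigma$ cross a column of seven unit squares, and seven more cross a row. So $28$ images of $\sigma$ under $\mathcal G$ form a circuit which separates $\partial B(x,1)$ from $\partial B(x,10)$. Some image $g\sigma$ meets $n/28$ of the paths. Pulling back one meeting point for each of them, we get $n/28$ points of $\sigma\cap K$ such that $|y-y'|\geq\delta(y)$ for any two. No leaf contains two of these points.

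\emph{Construction of a system.} Let $h(y)$ be the least number of leaves met by a path in $[0,1]^2$ from the bottom to $y$. Then $h\leq C_6$ on the bottom and $h\geq n/28$ on the top. Also, $h$ is locally constant outside the leaves, and $|h-h(y)|\leq C_6$ on $B(y,\delta(y)/2)$.

Let $t\leq n/28-10C_6$ be a positive multiple of $10C_6$. Let $S_t$ be the union of the leaves containing a point with $|h-t|\leq C_6$. Every path from the bottom to the top meets $S_t$, at the infimum of the times at which $h\geq t$. Therefore a component of $S_t$ joins the left and right sides. The boundaries of its leaves contain an arc $\alpha_t\subset K$ which joins these sides and meets them only at its endpoints.

Within distance $\delta(y)/2$ of a point $y\in S_t$ we have $|h-t|\leq3C_6$. So such a disc meets no other $S_{t'}$, and it meets neither the top nor the bottom. Thus the arcs $\alpha_t$ form an $n'$-system with $n'\geq cn$. Each leaf contributes at most $C$ to its cost, so $n'\kappa(n')\leq Cm$. Lemma~\ref{lem:kappa} completes the proof. \qed

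\section{A determinant inequality for planar diffusions}
\label{sec:det}
We deduce Lemma~\ref{lem:det} from Fomin's identity \cite{fomin}, which we state first. Consider a finite Markov chain which is absorbed almost surely, with distinct absorbing states $b_1,\dots,b_N$ and possibly others. Let $\omega_1,\dots,\omega_N$ be independent trajectories from distinct nonabsorbing states. Write $LE$ for chronological loop erasure. Then
\begin{equation}
\label{eqn:fomin}
\det\big(\Pb(\omega_i\text{ ends at }b_j)\big)=\sum_\pi\sgn(\pi)\,\Pb(\mathcal E_\pi)\ ,
\end{equation}
where $\mathcal E_\pi$ is the event that $\omega_i$ ends at $b_{\pi(i)}$ for all $i$ and that $\omega_k\cap LE(\omega_j)=\emptyset$ for all $j<k$.

\begin{proof}[Proof of Lemma~\ref{lem:det}]
Let $T_i'$ be the component of $T_i\cap\overline D$ containing $x_i$, and put $J_i=T_i'\cap\partial D$. Let $\xi^1,\dots,\xi^N$ be independent diffusions started at $x_1,\dots,x_N$.

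Take a finite set $V\subset X\cap D$ containing the fan. Let $\omega_i$ record the successive distinct points of $V$ visited by $\xi^i$ before it leaves $D$, followed by $b_j$ if it exits in $J_j$, and by an additional state otherwise. This is a finite Markov chain, and the left hand side of \eqref{eqn:fomin} is the determinant in the lemma. If each $\xi^i$ stays in $T_i$ until it leaves $D$, then $\mathcal E_{\mathrm{id}}$ occurs. So $\Pb(\mathcal E_{\mathrm{id}})\geq\theta_1\cdots\theta_N$. It remains to show that $\Pb(\mathcal E_\pi)\to0$ for odd $\pi$ as $V$ increases to a dense subset of $X\cap D$.

Each step of $\omega_i$ corresponds to a piece of $\xi^i$. By \eqref{eqn:points}, almost surely $\xi^i$ visits the dense set arbitrarily soon, and arbitrarily close by, after each rational time before its exit. So it visits at least two points of that set during any time interval in which it moves. By compactness, the largest diameter of a piece tends to zero almost surely.

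On $\mathcal E_\pi$, the pieces corresponding to the steps of $LE(\omega_i)$ form a continuum $E_i$ which joins $x_i$ to $J_{\pi(i)}$. Suppose that the $E_i$ are disjoint. Apply Lemma~\ref{lem:topology}(a) to the $E_i$ and to the $T_i'$. It follows that $\pi$ preserves the cyclic order. So $\pi$ is a rotation, and it is even because $N$ is odd. Hence for odd $\pi$ there are $j<k$ with $E_j\cap E_k\neq\emptyset$.

Fix small numbers $\eta<\rho$. Outside an event whose probability tends to zero as $V$ grows, all pieces have diameter less than $\eta$. Then $\xi^k$, no later than its exit from $D$, comes within $\eta$ of a point $y\in V\cap LE(\omega_j)$. Condition on $\xi^j$ and stop $\xi^k$ at the first such time. By \eqref{eqn:points}, it then hits $y$ before moving a distance $\rho$, except with a probability which tends to zero with $\eta$, uniformly in $V$.

On $\mathcal E_\pi$ the point $y$ is not in $\omega_k$, so $\xi^k$ must leave $D$ on its way to $y$. Therefore $y$ is within $2\rho$ of $J_{\pi(k)}$. But then $\xi^j$ comes within $2\rho$ of $J_{\pi(k)}$ and afterwards exits in $J_{\pi(j)}$. These two compact sets are disjoint, so by \eqref{eqn:points} the probability of this tends to zero with $\rho$, independently of $V$. Now let $V$ grow, then let $\eta\to0$, and then $\rho\to0$.
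\end{proof}

\end{document}
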